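\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
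\newcommand{\cN}{\mathcal{N}}
\newcommand{\CE}{\mathsf{C}}
\newcommand{\bM}{\mathbf{M}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\et}{\textnormal{\'et}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\MIC}{\mathrm{MIC}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\RInd}{R\mathrm{Ind}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\ch}{\mathrm{ch}}

\begin{document}

\title[A Matsushima formula in characteristic $p$]{A Matsushima formula in characteristic $p$ and the coherent weight part of Serre's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the coherent cohomology, in every degree, of automorphic bundles of generic weight on the special fiber of a Shimura variety of Hodge type, away from the eigensystems of the boundary. It is obtained from the cohomology of the line bundle of the same weight on $G/B$ by applying an exact functor, which is a direct summand of middle degree de Rham cohomology. The weight may lie in any Weyl chamber and may have size up to the order of $p^2$. For compact Shimura varieties it follows that Hirzebruch proportionality holds mod $p$ in each degree separately. For stable eigensystems we obtain an exact formula for coherent multiplicities in terms of Serre weights. Along the way we prove the generic concentration of de Rham cohomology and the generic equality of de Rham and \'etale Serre weights, both conjectured by Ortiz.
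\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this article is to determine the weights and degrees in which a mod $p$ Hecke eigensystem occurs in the coherent cohomology of a Shimura variety, in terms of its Serre weights.

Let $\Sh$ be a Shimura variety of Hodge type of dimension $d\ge 1$, with group $G$ and neat level, hyperspecial at $p$. Let $X$ be the special fiber over $k=\overline{\F}_p$ of a smooth toroidal compactification, with boundary $D$. Let $\mathbb{T}$ be the spherical Hecke algebra over $W(k)$ away from $p$ and the bad primes, and let $\m\subset\mathbb{T}$ be a maximal ideal. A Serre weight is an irreducible $k$-representation of $G(\F_p)$, and the weight part of Serre's conjecture concerns the set
$$W(\m)=\{F \text{ a Serre weight}:\ \H^\bullet_{\et}(\Sh_{\overline{\Q}_p},F)_\m\neq0\}.$$

The special fiber offers two other notions of weight. The simple $G$-modules $L(\lambda)$ give flat bundles on $X$. Ortiz \cite{Or1} defines $W_{\dR}(\m)$ by their de Rham cohomology, for $p$-restricted $\lambda$. He conjectures that $W_{\dR}(\m)=W(\m)$, and that de Rham cohomology of generic weight lies in degree $d$ \cite[Conj.~1.1, 1.2]{Or1}. The dual Weyl modules of the Levi subgroup $M$ of the Hodge parabolic give automorphic bundles $\omega(\kappa)$. With $\eta$ the weight of $\Omega^d_X(\log D)$, one asks when
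\begin{equation}\label{question}
\H^i(X,\omega(\kappa+\eta))_\m\neq0 .
\end{equation}
For Hilbert modular forms and $i=0$ there is a conjecture of Diamond--Sasaki \cite{DS}. Finding an analogue in higher rank is one of the motivations of \cite{Or1}. For $i>0$, the general results available concern $p$-small weights, by Lan--Suh \cite{LS1,LS2}, or weights in or near the ample cone \cite{Ale,Yang}.

We answer \eqref{question} for generic weights. Put
$$\|\lambda\|=\max_{\alpha\in\Phi}|\langle\lambda,\alpha^\vee\rangle|,\qquad
\delta(\lambda)=\min_{\alpha\in\Phi}\mathrm{dist}\big(\langle\lambda+\rho,\alpha^\vee\rangle,\,p\Z\big).$$
We call $\delta(\lambda)$ the \emph{depth} of $\lambda$, and we say that $\lambda$ is \emph{$C$-deep} if
$$\delta(\lambda)\ge C\,(1+\|\lambda\|/p).$$
For weights of size $O(p)$, such as the Weyl translates of $p$-restricted weights, this is the usual notion of genericity. For large $p$ it also holds for most weights of size up to a small multiple of $p^2$.

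A \emph{block} is a set of weights $\chi=[\kappa]=W_M\cdot\kappa+pX^*(T)$. Let $\Rep_\chi(M)$, resp.\ $\Rep_\chi(G)$, consist of the modules whose composition factors have highest weights in $\chi$, resp.\ $W\cdot\chi$. Such a module is $C$-deep if $\delta(\chi)\ge C(1+\|\nu\|/p)$ for all its weights $\nu$. Let $Q\supseteq B$ be the parabolic opposite to the Hodge parabolic, and let $\cE(N)$ be the automorphic bundle of an $M$-module $N$.

We use three conditions on $\m$, stated precisely in Definition~\ref{conditions}. It is \emph{cuspidal} if it does not occur in the coherent cohomology of the boundary; this is automatic when $\Sh$ is compact. It is \emph{concentrated} if it occurs in \'etale cohomology only in degree $d$. It is \emph{stable} if in characteristic $0$ the members of a discrete series packet contribute equally to it.

\begin{theorem}\label{thmA}
There is a constant $C$, depending only on the Shimura datum, with the following property. For each block $\chi$ there is a functor $\bM_\chi$ from $\Rep_\chi(G)$ to $\mathbb{T}$-modules, which up to a Frobenius twist is a direct summand of $\H^d_{\dR}(X,-)$, such that for cuspidal $\m$:
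\begin{enumerate}
\item If $V\in\Rep_\chi(G)$ is $C$-deep, then $\H^i_{\dR}(X,V)_\m=0$ for $i\neq d$. The functor $\bM_\chi(-)_\m$ is exact on such modules.
\item If $N\in\Rep_\chi(M)$ is $C$-deep, then for every $i$ there is an isomorphism of $\mathbb{T}$-modules, natural in $N$,
$$\H^i(X,\cE(N\otimes\eta))_\m\cong\bM_\chi\big(\H^i(G/Q,N)\big)_\m .$$
In particular $\H^i(X,\omega(\kappa+\eta))_\m\cong\bM_{[\kappa]}(\H^i(G/B,\kappa))_\m$ for $M$-dominant $C$-deep $\kappa$.
\end{enumerate}
\end{theorem}

Over $\mathbb{C}$, a sufficiently regular weight has cohomology in a single degree on both sides, and the value of the functor is the multiplicity space of a discrete series representation, as in Matsushima's formula \cite{GS}. In characteristic $p$ the Borel--Weil--Bott theorem fails on $G/B$. Theorem~\ref{thmA} says that its analogue on $X$ fails in exactly the same way.

\begin{cor}\label{corB}
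Let $\Sh$ be compact, and let $v$ be the Euler characteristic of $\Omega^d_X$. For every $M$-dominant $C$-deep weight $\kappa$ and every $i$,
$$\dim\H^i(X,\omega(\kappa+\eta))=v\cdot\dim\H^i(G/B,\kappa).$$
The same identity holds for the kernels of $p$ on the two cohomology groups over $W(k)$.
\end{cor}

The alternating sum of these identities is Hirzebruch's proportionality principle \cite{Hir}. Keeping track of the Hecke action gives the link with Serre weights. For the next two theorems we assume that $G^{\mathrm{der}}$ is simply connected. The Serre weights are then the modules $F(\lambda)=L(\lambda)|_{G(\F_p)}$, for $\lambda$ in the set $X_1(T)$ of $p$-restricted weights.

\begin{theorem}\label{thmC}
Let $\m$ be cuspidal and concentrated.
\begin{enumerate}
\item If $\lambda\in X_1(T)$ is $C$-deep, then for every $i$
$$\dim\H^i_{\dR}(X,L(\lambda))_\m=\dim\H^i_{\et}(\Sh_{\overline{\Q}_p},F(\lambda))_\m .$$
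\item If $\m$ is also stable, and $\kappa$ is $M$-dominant and $C$-deep, then for every $i$
$$\dim\H^i(X,\omega(\kappa+\eta))_\m=\frac1{|W^M|}\sum_{F}\big[\H^i(G/B,\kappa)|_{G(\F_p)}:F\big]\cdot\dim\H^d_{\et}(\Sh_{\overline{\Q}_p},F)_\m ,$$
where $F$ runs over the Serre weights. Hence \eqref{question} holds if and only if $\H^i(G/B,\kappa)|_{G(\F_p)}$ has a Jordan--H\"older factor in $W(\m)$.
\end{enumerate}
\end{theorem}

We regard (2) as the weight part of Serre's conjecture for coherent cohomology. For $i=0$ and $p$-restricted $\kappa$ it is the equivalence expected in \cite[(1.1)]{Or1}. If $\m$ has only generic Serre weights, then no genericity is needed on the coefficients, and singular weights are allowed.

\begin{theorem}\label{thmD}
There is a constant $C'$, depending only on the Shimura datum, with the following property. Let $\m$ be cuspidal and concentrated, and let $r\ge0$. Suppose that $W(\m)$ is non-empty and that $\delta(\lambda)\ge C'(1+r/p)$ for all $F(\lambda)\in W(\m)$. Then Theorem~\ref{thmC}(1) holds for all $\lambda\in X_1(T)$, so that $W_{\dR}(\m)=W(\m)$. If $\m$ is stable, Theorem~\ref{thmC}(2) holds for all $M$-dominant $\kappa$ with $\|\kappa\|\le r$.
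\end{theorem}

Theorem~\ref{thmA}(1) proves \cite[Conj.~1.2]{Or1} for the Siegel threefold and for all compact unitary Shimura varieties. Theorem~\ref{thmC}(1) then gives \cite[Conj.~1.1(2)]{Or1} for these varieties wherever \'etale concentration is known. Ortiz proved both for compact $U(2,1)$ with $p$ split, and the second for one upper alcove of $\mathrm{GSp}_4$.

\begin{remark}
For other non-compact Shimura varieties we do not check that an irreducible Galois representation forces $\m$ to be cuspidal. Stability is likewise a hypothesis; some known cases are listed after Definition~\ref{conditions}. We do not compute the constants, and we do not describe $W(\m)$ itself in Galois terms. The shape of the depth condition cannot be improved, see Example~\ref{sharp}.
\end{remark}

\subsection{Methods}
In \cite{Or1}, following \cite{LPo}, de Rham cohomology is filtered by coherent cohomology through BGG resolutions. We use the conjugate filtration instead, and we get a direct sum decomposition. The proof has three steps.

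First, the Frobenius pushforward of the de Rham complex of $V$ splits according to the blocks of $M$. Its cohomology sheaves are governed by the Lie algebra homology $\H_\bullet(\fu,V)$, where $\fu$ is the nilradical of $\mathrm{Lie}\,Q$ (Theorem~\ref{decomposition}). This rests on Katz's formula for the $p$-curvature \cite{Katz}, on a derived form of Ogus's generalized Cartier isomorphism \cite{Ogus}, and on \cite{DI} for trivial coefficients only. For $p$-small weights Shen \cite{Shen} had related the $p$-curvature complex to the BGG complex. The splitting is analogous to the one defined by the Sen operator of Drinfeld and Bhatt--Lurie \cite{BL}.

Second, if $V$ is the complex $R\Gamma(G/Q,N)$, then one of the summands is the single vector bundle $\cE(N\otimes\eta)$ (Corollary~\ref{summand}). The underlying fact, Proposition~\ref{localization}, is a form of the localization theorem of Bezrukavnikov--Mirkovi\'c--Rumynin \cite{BMR}. We give a direct proof in the case we need.

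Third, the translation principle exhibits the de Rham complex of $V$ as a summand of a de Rham complex twisted by a high power of the Hodge bundle, where Kodaira vanishing applies. Trading a change of weight for a power of the Hodge bundle is an idea of Lan--Suh \cite{LS1}, and amplifying positivity by Frobenius goes back to Deligne, Illusie and Raynaud \cite{DI}. A parallel vanishing theorem for rational completed cohomology is due to Lan--Pan \cite{LPa}.

\subsection{Notation}
\begin{itemize}
\item We also write $G$ for the special fiber over $k$ of the reductive model. Let $P$ be the Hodge parabolic, $M$ its Levi, and $Q=MU$ the opposite parabolic. The Lie algebras of $M,Q,U$ are $\fl,\fq,\fu$. The last one is abelian of dimension $d$.
\item Fix $T\subseteq B\subseteq Q$ with $T\subseteq M$. As in \cite{Jan}, the roots of $B$ are negative. We write $\Phi$ for the roots, $\rho,\rho_M$ for the half sums of positive roots, $W,W_M$ for the Weyl groups, $W^M$ for the minimal representatives of $W_M\backslash W$, and $w\cdot\lambda=w(\lambda+\rho)-\rho$. Then $\eta=\det\fu^*$ is dominant.
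\item $V(\lambda)$ and $V_M(\kappa)$ are the dual Weyl modules of $G$ and $M$, with socles $L(\lambda)$ and $L_M(\kappa)$. The Weyl characters $\ch(\kappa)$ and $\ch_M(\kappa)$ are defined for all $\kappa$. Modules for $M$ are inflated to $P$ and $Q$. We put $\RInd N=R\Gamma(G/Q,N)$. By Kempf vanishing, $\H^i(G/Q,V_M(\kappa))=\H^i(G/B,\kappa)$.
\item For a module $V$, $\|V\|$ is the maximum of $\|\nu\|$ over its weights. The depth is invariant under the dot action and under $pX^*(T)$. It satisfies $\delta\le p/2$ and $|\delta(\lambda+\nu)-\delta(\lambda)|\le\|\nu\|$.
\item The letters $c,c_0,c_1,c_2$ denote constants $\ge1$ depending only on the Shimura datum. The value of $c$ may change from line to line. We always assume $p\ge c$, which is harmless because a $C$-deep weight exists only if $p\ge2C$. In particular $p>\max(2,\dim G/B)$ and $pX^*(T)\cap\Z\Phi=p\Z\Phi$.
\end{itemize}
We use two standard consequences of the strong linkage principle and of Brauer's formula \cite[II.6.13, II.5.8]{Jan}.
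\begin{itemize}
\item[(L1)] The Grothendieck group of the modules of norm $\le r$ in $\Rep_\chi(G)$, or in $\Rep_\chi(M)$, is spanned by the dual Weyl modules among them. If $N\in\Rep_\chi(M)$, then $\H^i(G/Q,N)$ lies in $\Rep_\chi(G)$ and has norm at most $\|N\|+\|\rho\|$.
\item[(L2)] The composition factors of $L_M(\kappa)\otimes N$ lie in blocks $[\kappa+\nu]$, with $\nu$ a weight of $N$. The analogous statement holds for $G$.
\end{itemize}

\section{The general setup}

\subsection{Automorphic bundles}
Fix a symplectic embedding $G\subseteq\mathrm{GSp}(H)$ with $\dim H=2g$. By Zarhin's trick we may take it to be integral and self-dual at $p$, with $g$ and the weights of $H$ independent of $p$ and of the level. Write $\Omega^j=\Omega^j_X(\log D)$, and let $\DR(\cV)=\cV\otimes\Omega^\bullet$ be the de Rham complex of a log connection. Let $\Fr$ be the absolute Frobenius of $X$ and $\sigma$ that of $k$. For a $G$-module $V$, the twist $V^\sigma=k\otimes_{\sigma,k}V$ is again a $G$-module, because $G$ is defined over $\F_p$. This operation preserves norms and depths.

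We use the following known facts, for a suitable smooth projective cone decomposition.
\begin{itemize}
\item[(G1)] The pair $(X,D)$ lifts to a smooth projective scheme over $W(k)$ with a relative simple normal crossing divisor. The Hodge line bundle $\omega$ is nef. There is an effective divisor $D'$ supported on $D$ such that $\omega^n(-D')$ is ample for $n\gg0$. See \cite{Kis,MP} and \cite[V.5]{FC}.

\item[(G2)] The Hodge filtration gives an exact tensor functor $\cE$ from $\Rep(P)$ to vector bundles on $X$, defined over $W(k)$. We put $\omega(\kappa)=\cE(V_M(\kappa))$. For $V\in\Rep(G)$ the bundle $\cE(V)$ has an integrable log connection, whose cohomology is $\H^\bullet_{\dR}(X,V)$. The Kodaira--Spencer map identifies $\Omega^1$ with $\cE(\fu^*)$. It identifies the graded complex of $\DR(\cE(V))$ for the Hodge filtration with the image under $\cE$ of the Chevalley--Eilenberg complex $V\otimes\wedge^\bullet\fu^*$. See \cite{MP,Or2}.

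\item[(G3)] The conjugate filtration gives an exact $\sigma$-semilinear tensor functor $\cC$ from $\Rep(Q)$ to vector bundles with integrable log connection, such that
$$\cC(V)=\cE(V^\sigma)\ \text{ for }V\in\Rep(G),\qquad \cC(N)=\Fr^*\cE(N)\ \text{ for }N\in\Rep(M),$$
the latter with its canonical connection. Up to a sign, the $p$-curvature $\cC(V)\to\cC(V)\otimes\Fr^*\Omega^1$ is the image under $\cC$ of the action map $V\to V\otimes\fu^*$. The functor is the $G$-zip of \cite{Zh} and \cite[Thm.~6.2.1]{GK}. The assertions about connections can be tested on the interior and on the faithful module $H$, where they are \cite[Thm.~3.2]{Katz}; see also \cite{Shen}.

\item[(G4)] Hecke operators come from proper log \'etale correspondences $X\leftarrow X'\to X$, defined over $W(k)$ and compatible with $\cE$ and $\cC$. They act by pullback and trace on the cohomology of any perfect complex whose formation commutes with these pullbacks, and on that of its twist by $\cO(-D)$.

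\item[(G5)] In characteristic $0$, the de Rham and \'etale cohomology of $V(\lambda)$ are isomorphic as Hecke modules after extending scalars. Moreover $\H^0(\omega(\lambda+\eta)(-D))$ embeds in $\H^d_{\dR}(V(\lambda))$. See \cite{Fal}, \cite[VI.5]{FC} and \cite{HZ}.
\end{itemize}
We have $\omega=\cE(\theta)$, where $\theta$ is the character of $P$ on the determinant of the Hodge filtration of $H$. Since $P$ is the stabilizer of that filtration, $\theta$ is dominant and $\langle\theta,\alpha^\vee\rangle\ge1$ for the simple roots $\alpha$ outside $M$. The canonical bundle of $X$ is $\cE(\eta)(-D)$.

For $M$-dominant $\kappa$ put
$$e_\m(\kappa)=\sum_i(-1)^i\dim\H^i(X,\omega(\kappa+\eta))_\m .$$
By the universal coefficient sequence, this number can be computed in characteristic $0$.

\begin{defn}\label{conditions}
A maximal ideal $\m\subset\mathbb{T}$ is
\begin{enumerate}
\item \emph{cuspidal} if $\H^\bullet(X,\cE(N)(-D))_\m\to\H^\bullet(X,\cE(N))_\m$ is bijective for all $N\in\Rep(M)$;
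\item \emph{concentrated} if $\H^i_{\et}(\Sh_{\overline{\Q}_p},F)_\m=0$ for all $i\ne d$ and all Serre weights $F$;
\item \emph{stable} if for every regular dominant $\lambda$ the number $(-1)^{\ell(w)}e_\m(w\cdot\lambda)$ is independent of $w\in W^M$.
\end{enumerate}
\end{defn}

For the Siegel threefold, $\m$ is cuspidal if its Galois representation is irreducible \cite[\S4]{Or1}, and it is then stable by Arthur's multiplicity formula \cite{GT}. For Kottwitz's simple Shimura varieties every $\m$ is cuspidal and stable \cite{Kot}. Concentration is known in great generality when $\m$ is non-Eisenstein and generic at an auxiliary prime \cite{CS,HL,YZ}. None of these facts is used in the proofs.

\subsection{A uniform vanishing theorem}
We need a crude vanishing theorem, valid for arbitrary modules, with constants independent of $p$ and of the level. Much finer positivity results for line bundles are in \cite{Ale,Yang}.

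Let $\pi:Y\to X$ be the bundle with fiber $M/(B\cap M)$ attached to $\cE$. It carries line bundles $\cL(\nu)$ with $R\pi_*\cL(\nu)=\omega(\nu)$ for $M$-dominant $\nu$. Its canonical bundle is $K_Y=\cL(\eta-2\rho_M)(-\pi^*D)$.

\begin{lemma}\label{nef}
If $\nu$ is $M$-dominant and $n\ge c\|\nu\|$, then $\cL(\nu)\otimes\omega^n$ is nef.
\end{lemma}

\begin{proof}
Let $\cA\subset\cE(H)$ be the Hodge bundle. It has rank $g$ and determinant $\omega$, and the quotient is $\cA^*$. The conjugate filtration makes $\Fr^*\cA$ a quotient of $\cE(H)$.

Pull back to a smooth projective curve. Let $s(\cF)$ be the supremum of the $t\in\Q$ such that the twist of $\cF$ by a $\Q$-divisor of degree $-t$ is nef. Nefness passes to quotients, extensions and tensor products \cite{Bar}, and $s(\Fr^*\cF)=p\,s(\cF)$. Put $s=s(\cA)$ and $e=\deg\omega\ge0$. From $\cA^*=\wedge^{g-1}\cA\otimes\omega^{-1}$ we get $s(\cA^*)\ge(g-1)s-e$. Hence
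$$ps\ge s(\cE(H))\ge\min\big(s,\,(g-1)s-e\big).$$
For $p\ge g$ this forces $s\ge-e$, and then $s(\cA^*)\ge-ge$. So $(\cA\oplus\cA^*)\otimes\omega^g$ is nef on $X$.

Choose $M$-dominant weights $\nu_1,\dots,\nu_l$ such that every $M$-dominant $\nu$ is a character of $G$ plus a sum of at most $c\|\nu\|$ of the $\nu_j$. Since $H$ is faithful, there is $b$ such that in characteristic $0$ each $V_M(\nu_j)$ is a summand of the $M$-module $(H\oplus H^*\oplus 1)^{\otimes b}$. The same holds over $k$ for $p\ge c$, because all the $M$-dominant weights involved lie in the lowest alcove of $M$. So $\omega(\nu_j)\otimes\omega^{bg}$ is nef, and so is the quotient $\cL(\nu_j)\otimes\omega^{bg}$ of its pullback to $Y$.

Finally, a character $\nu$ of $G$ gives a torsion line bundle. Indeed $\cE(\nu^\sigma)=\cE(\nu)^p$ by (G3), and $\sigma$ has finite order on characters.
\end{proof}

\begin{prop}\label{vanishing}
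There is $c_0$ such that the following holds for $p\ge c_0$. If $N\in\Rep(P)$, $\|N\|\le p^2/c_0$ and $n\ge c_0(p+\|N\|)$, then
$$\H^i(X,\cE(N)\otimes\omega^n(-D))=0\ \text{ for }i>0,\qquad \H^i(X,\cE(N)\otimes\omega^{-n})=0\ \text{ for }i<d .$$
\end{prop}

\begin{proof}
By Serre duality it suffices to prove the first assertion, and we may assume $N\in\Rep(M)$.

\emph{Step 1: $N=V_M(\nu)$ and $n\ge c(1+\|\nu\|)$.} We use the following case of \cite[Cor.~3.8]{Hara}. Let $Y$ be smooth projective of dimension less than $p$, with a simple normal crossing divisor, and suppose that the pair lifts to $W_2(k)$. If $A$ is an ample $\Q$-divisor whose fractional part is supported on that divisor, then $\H^i(Y,K_Y(\lceil A\rceil))=0$ for $i>0$.

Let $L=\cL(\nu+2\rho_M-\eta)\otimes\omega^n$. The line bundle $L\otimes\omega^{-1}$ is $\pi$-ample, and it is nef by Lemma~\ref{nef}. For large $m$ the $\Q$-divisor $\omega-D'/m$ is ample on $X$. So $A=L-\pi^*D'/m$ is ample, and $\lceil A\rceil=L$. We conclude because $R\pi_*(K_Y\otimes L)=\omega(\nu)\otimes\omega^n(-D)$. The same vanishing follows for any module with a good filtration, that is, a filtration by dual Weyl modules.

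\emph{Step 2: $N\otimes\St$ has a good filtration,} where $\St=V_M((p-1)\rho_M)$ is the Steinberg module. By \cite[II.4.16]{Jan} we must show that $\H^1(M,N')=0$ for $N'=\Delta^*\otimes N\otimes\St$ and every Weyl module $\Delta$. This is automatic unless the highest weight of $\Delta$ is below that of a composition factor of $N\otimes\St$. We may therefore assume $\|N'\|\le2\|N\|+cp$.

The module $\St$ is injective over the Frobenius kernel $M_1$ \cite[II.10.2]{Jan}. So $\H^1(M,N')=\H^1(M/M_1,N'^{M_1})$. After untwisting by Frobenius, $N'^{M_1}$ has norm at most $2p/c_0+c$. For large $c_0$ the highest weights of its composition factors lie in the lowest alcove. These factors are then dual Weyl modules, which have no $\H^1$.

\emph{Step 3.} As $\St$ is self-dual, there is a surjection $R=\St\otimes\St\to k$. It gives an exact bar complex
$$\cdots\to N\otimes R^{\otimes2}\to N\otimes R\to N\to0 .$$
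For $j\ge1$ the module $N\otimes R^{\otimes j}$ has a good filtration, by Step 2 and \cite[II.4.21]{Jan}. For $j\le d$ its norm is at most $\|N\|+cp$, so Step 1 applies to it. Since $X$ has dimension $d$, the proposition follows by dimension shifting.
\end{proof}

\section{Block decompositions of the de Rham complex}

For $V\in\Rep(Q)$ let $\CE(V)=V\otimes\wedge^\bullet\fu$ be the Chevalley--Eilenberg complex, placed in degrees $[-d,0]$. It is a complex of $Q$-modules computing $\H_\bullet(\fu,V)$. The cochain complex $V\otimes\wedge^\bullet\fu^*$ is $\CE(V)\otimes\eta[-d]$. We extend $\CE$ to complexes by taking total complexes.

By the mod $p$ Harish-Chandra isomorphism \cite{KW}, the algebra $(U\fl)^M$ acts on $L_M(\kappa)$ by a character which determines, and is determined by, the block $[\kappa]$. There are finitely many blocks. We fix $z\in(U\fl)^M$ whose values $z(\chi)$ on the blocks are distinct. A subscript $\chi$ denotes the generalized $z(\chi)$-eigenspace of $z$.

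\subsection{The case of the flag variety}

\begin{lemma}\label{blocks}
Let $V\in\Rep_{[\kappa]}(G)$ and $N\in\Rep(Q)$. Every block occurring in $\H_\bullet(\fu,V\otimes N)$ has the form $[w\cdot\kappa+\nu]$, with $w\in W$ and $\nu$ a weight of $N$.
\end{lemma}

\begin{proof}
Filtering $N$, we may assume that $U$ acts trivially on it. Then $\H_\bullet(\fu,V\otimes N)=\H_\bullet(\fu,V)\otimes N$, and by (L2) we may assume $N=k$.

This case is the Casselman--Osborne lemma, whose proof works in any characteristic. An element $\zeta\in(U\mathfrak g)^G$ is congruent modulo $\fu\, U\mathfrak g$ to an element $\zeta'\in(U\fl)^M$. Both act on the universal $\delta$-functor $\H_\bullet(\fu,-)$ on $\mathfrak g$-modules. They agree in degree $0$, hence in all degrees. So if $L_M(\kappa')$ occurs in $\H_\bullet(\fu,V)$, then $\kappa'$ and $\kappa$ define the same character of $(U\mathfrak g)^G$. This means $\kappa'\in W\cdot\kappa+pX^*(T)$.
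\end{proof}

\begin{lemma}\label{separation}
Let $w\in W$ and $\nu\in\Z\Phi$ with $\|\nu\|<\delta(\kappa)$. If $w\cdot\kappa+\nu\in[\kappa]$, then $\nu=0$ and $w\in W_M$.
\end{lemma}

\begin{proof}
Write $w\cdot\kappa+\nu=w'\cdot\kappa+p\xi$ with $w'\in W_M$. Then $p\xi\in\Z\Phi$, so $\xi\in\Z\Phi$. Thus $w\cdot\kappa+\nu$ and $w\cdot\kappa$ lie in one orbit of the affine Weyl group. They also lie in the same open alcove. That group acts simply transitively on alcoves, so $\nu=0$ and $w=w'$.
\end{proof}

We will twice use the following form of the Weyl character formula:
\begin{equation}\label{weyl}
\ch(\kappa)\cdot\sum_j(-1)^j[\wedge^j\fu]=\sum_{w\in W^M}(-1)^{\ell(w)}\ch_M(w\cdot\kappa).
\end{equation}

\begin{prop}\label{localization}
Suppose that $\delta(\chi)\ge c$, and let $N\in\Rep_\chi(M)$. Then $\H_j(\fu,\RInd N)_\chi=0$ for $j\ne0$, and the evaluation map $\RInd N\to N$ induces an isomorphism
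$$\H_0(\fu,\RInd N)_\chi\xrightarrow{\ \sim\ }\H_0(\fu,N)=N .$$
\end{prop}

\begin{proof}
Let $Z=G/Q$, with base point $x$. Let $\cN$ and $\cO(1)$ be the equivariant bundles with fibers $N$ and $\eta$ at $x$. The line bundle $\cO(1)$ is very ample \cite[II.8.5]{Jan}. Write $\chi=[\kappa]$.

If $\cF$ is a $Q$-equivariant vector bundle on $Z$, then $\fq$ acts on its local sections by operators which commute with $p$th powers of functions. So $\CE(\cF)=\cF\otimes\wedge^\bullet\fu$ is a complex of vector bundles on the Frobenius twist $Z^{(1)}$, and $z$ acts linearly on it. The summand $\CE(\cF)_\chi$ is again a complex of vector bundles in degrees $[-d,0]$, and it is exact in $\cF$. For $n\gg0$, Serre vanishing gives
\begin{equation}\label{serre}
\Gamma\big(Z^{(1)},\cH^{-i}(\CE(\cF)_\chi)(n)\big)=\H_i\big(\fu,\Gamma(Z,\cF(pn))\big)_\chi .
\end{equation}

\emph{Step 1: $\CE(\cN)_\chi$ is exact away from $x$.} Let $E\subset V(\eta)=\Gamma(Z,\cO(1))$ be the $Q$-submodule of sections vanishing at $x$. Its weights are $<\eta$, and it generates $\cO(1)$ away from $x$. So the $Q$-equivariant Koszul complex with terms
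$$\cF_j=\wedge^jE\otimes\cN(-j),\qquad 0\le j\le\dim E,$$
is exact away from $x$. It is enough to show that $\CE(\cF_j)_\chi$ is exact for $j\ge1$.

Suppose it is not. By (L1) we have $\Gamma(Z,\cN(pn-j))\in\Rep_{[\kappa-j\eta]}(G)$. Then \eqref{serre} and Lemma~\ref{blocks} give $w\in W$ and a weight $\nu$ of $\wedge^jE$ with
$$w\cdot\kappa+(\nu-jw\eta)\in[\kappa].$$
Here $\nu-jw\eta$ lies in $\Z\Phi$ and has norm at most $2\|\eta\|\dim E$, which we may assume is less than $\delta(\chi)$. By Lemma~\ref{separation}, $w\in W_M$ and $\nu=jw\eta=j\eta$. This contradicts $\nu<j\eta$.

\emph{Step 2.} The complex $\CE(\cN)_\chi$ has length $d=\dim Z$ and its homology has finite length. By the acyclicity lemma \cite{PS}, it is a resolution of a skyscraper sheaf $S$ at $x$, in degree $0$.

Its hypercohomology is $\H_\bullet(\fu,\RInd N)_\chi$. To see this, take an injective resolution $I^\bullet$ of the $Q$-module $N$. The associated equivariant sheaves form an acyclic resolution of $\cN$, with global sections $\mathrm{Ind}_Q^GI^\bullet$ \cite[I.5.12]{Jan}. This proves the vanishing for $j\neq0$. It also identifies the map in the statement with the map $S\to N$ given by evaluation at $x$. That map is surjective, because $\cN\to N$ is surjective and $N=N_\chi$.

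\emph{Step 3: $\dim S=\dim N$.} Both sides are additive in $N$, so we may take $N=V_M(\kappa)$. Then $\RInd N$ has character $\ch(\kappa)$, and the character of $S$ is the part of \eqref{weyl} in the block $\chi$. By Lemma~\ref{separation} this is $\ch_M(\kappa)$.
\end{proof}

\subsection{The case of the Shimura variety}
Define a triangulated functor from $D^b(\Rep(Q))$ to perfect complexes on $X$ by
$$\cK(V)=\Fr_*\DR(\cC(V))[d].$$
It is $k$-linear. For $V\in\Rep(G)$, the group $\H^i(X,\cK(V))$ is $\H^{d+i}_{\dR}(X,V^\sigma)$, with $k$ acting through $\sigma$. For $N\in\Rep(M)$, the projection formula and the Cartier isomorphism give
\begin{equation}\label{cartier}
\cH^{-j}\cK(N)=\cE(N)\otimes\Omega^{d-j}.
\end{equation}
Every $Q$-module is filtered by $M$-modules. So \eqref{cartier} shows that the formation of $\cK$ commutes with the pullbacks in (G4). The resulting action of the Hecke correspondences is the usual one on de Rham cohomology, because traces commute with $p$th powers.

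Let $\MIC$ be the category of $\cO_X$-modules with integrable log connection. The exact functor $\Fr^*$, with the canonical connection, is left adjoint to the functor of horizontal sections. By the Spencer resolution, the derived right adjoint $D(\MIC)\to D(X)$ is $\Fr_*\DR$. Let $\varepsilon_\cV:\Fr^*\Fr_*\DR(\cV)\to\cV$ be the counit.

\begin{lemma}\label{pcurvature}
There is an isomorphism $\Fr^*\cK(V)\cong\cC(\CE(V)\otimes\eta)$ in $D(\MIC)$, natural in $V\in D^b(\Rep(Q))$.
\end{lemma}

\begin{proof}
For $\cV\in\MIC$ let $\Kos(\cV)=\cV\otimes\Fr^*\Omega^\bullet$ be the Koszul complex of the $p$-curvature. This is an exact functor to complexes in $\MIC$, and by (G3) we have $\Kos(\cC(V))[d]\cong\cC(\CE(V)\otimes\eta)$. A Frobenius pullback has zero $p$-curvature, so it is a subcomplex of its own Koszul complex. We obtain a natural map
$$\gamma:\Fr^*\Fr_*\DR(\cV)\longrightarrow\Kos(\Fr^*\Fr_*\DR(\cV))\xrightarrow{\ \Kos(\varepsilon_\cV)\ }\Kos(\cV).$$
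We claim that $\gamma$ is an isomorphism for $\cV=\cC(V)$. By d\'evissage we may assume $V\in\Rep(M)$. The claim is local, so we may assume $\cV=\cO_X$. We work on an affine open set where $\Omega^1$ has a basis $d\log t_1,\dots,d\log t_d$.

A section $e$ of $\cH^j(\Fr_*\Omega^\bullet)$ is a morphism $\cO_X\to\cO_X[j]$ in $D(\MIC)$, and $\gamma$ sends $1\otimes e$ to $\Kos(e)(1)\in\Fr^*\Omega^j$. On cohomology sheaves $\Kos(e)$ is linear over $\Fr^*\Omega^\bullet$. So Yoneda products go to exterior products, up to sign. The class $e=d\log t_i$ is the extension with basis $1,y$ and $\nabla y=1\otimes d\log t_i$. Then $\Kos(e)(1)$ is, up to sign, the $p$-curvature of $y$, which is $-\Fr^*d\log t_i$.

Hence $\cH^j(\gamma)$ is surjective for all $j$. By \eqref{cartier} its source and target are vector bundles of the same rank, so it is bijective.
\end{proof}

\begin{theorem}\label{decomposition}
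There is a decomposition of triangulated functors $\cK=\bigoplus_\chi\cK_\chi$, indexed by the blocks and compatible with Hecke correspondences, such that Lemma~\ref{pcurvature} induces
$$\Fr^*\cH^{-j}\cK_\chi(V)\cong\cC\big(\H_j(\fu,V)_\chi\otimes\eta\big).$$
\end{theorem}

\begin{proof}
We let $z$ act on $\Fr^*\cK$, and then we descend this action to $\cK$.

\emph{Step 1.} The obvious action of $z$ on $\CE(V)$ need not commute with $U$, so we change the model. Let $\mathsf B(V)$ be the bar resolution of the $U\fq$-module $V$, with terms $(U\fq)^{\otimes(n+1)}\otimes V$. Here $\fq$ acts by left multiplication on the first factor, and $Q$ acts diagonally, by conjugation on $U\fq$. The terms are free over $U\fu$. So there are quasi-isomorphisms of complexes of $Q$-modules
$$\CE(V)\longleftarrow\CE(\mathsf B(V))\longrightarrow\mathsf B(V)/\fu\,\mathsf B(V),$$
which are also equivariant for the action of $\fl\subset\fq$.

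The last complex has terms $U\fl\otimes(U\fq)^{\otimes n}\otimes V$. Left multiplication by $z$ on it commutes with $Q$, since $Q$ acts on $U\fl$ through $M$. It is functorial in the complex $V$, and it induces the usual action of $z$ on $\H_\bullet(\fu,V)$. We apply $\cC$, extended to infinite-dimensional modules by direct limits. By Lemma~\ref{pcurvature} we get a natural endomorphism $z_V$ of $\Fr^*\cK(V)$ in $D(\MIC)$.

\emph{Step 2.} Since $p>d$, the lift of $(X,D)$ defines a decomposition $\Fr_*\Omega^\bullet\cong\bigoplus_j\Omega^j[-j]$ in $D(X)$ \cite[2.1, 4.2]{DI}. Let $\varpi:\Fr_*\Omega^\bullet\to\cO_X$ be the projection. Put $A=\cK(V)$. By adjunction and the projection formula, $z_V$ corresponds to a map
$$\tilde z:A\to\Fr_*\DR(\Fr^*A)=A\otimes\Fr_*\Omega^\bullet,\qquad z_V=(1\otimes\varepsilon_{\cO})\circ\Fr^*\tilde z .$$
Define $z_V^\flat=(1\otimes\varpi)\circ\tilde z$. This is a natural endomorphism of $\cK$, compatible with shifts.

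We claim that $\Fr^*z_V^\flat$ and $z_V$ agree on cohomology sheaves. Forget the connections and restrict to an affine open set. Both $\varepsilon_\cO$ and $\Fr^*\varpi$ are maps $\bigoplus_j\Fr^*\Omega^j[-j]\to\cO_X$ which are the identity for $j=0$. Their other components lie in $\mathrm{Ext}^j(\Fr^*\Omega^j,\cO_X)=0$. So the two maps agree there, which proves the claim.

\emph{Step 3.} The endomorphism algebra of $\cK(V)$ is finite-dimensional, and idempotents split in the category of perfect complexes. So $\cK(V)$ is the direct sum of the generalized eigenobjects of $z_V^\flat$, naturally in $V$. Let $\cK_\chi(V)$ be the one with eigenvalue $z(\chi)$. Step 2 gives the formula for its cohomology sheaves. It also shows that no other eigenvalues occur, since $\Fr$ is faithfully flat. A direct summand of an exact triangle is exact, so $\cK_\chi$ is triangulated.

The functors $\cC$ and $\Kos$, the Spencer resolution, and hence the counit, commute with the log \'etale pullbacks in (G4). So does $\varpi$, because the correspondences are defined over $W(k)$ and local log Frobenius lifts extend uniquely along log \'etale maps. Therefore $z^\flat$ is compatible with Hecke correspondences.
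\end{proof}

\begin{cor}\label{summand}
If $\delta(\chi)\ge c$ and $N\in\Rep_\chi(M)$, then there is a natural Hecke equivariant isomorphism
$$\cK_\chi(\RInd N)\cong\cE(N\otimes\eta).$$
\end{cor}

\begin{proof}
Take the composite $\cK_\chi(\RInd N)\to\cK(N)\to\cH^0\cK(N)=\cE(N\otimes\eta)$. By Theorem~\ref{decomposition} and Proposition~\ref{localization}, its pullback by $\Fr$ is an isomorphism on cohomology sheaves.
\end{proof}

There is no bound on the size of $N$ in this corollary. The next statement is the translation principle.

\begin{cor}\label{translation}
Let $V\in\Rep_\chi(G)$, let $a\ge0$ be an integer with $2a\|\theta\|<\delta(\chi)$, and let $E=V(a\theta)$. Then $\cK(V)$ is a direct summand of both $\cK(V\otimes E^*\otimes a\theta)$ and $\cK(V\otimes E\otimes(-a\theta))$.
\end{cor}

\begin{proof}
Let $\cK'$ be the sum of the $\cK_{\chi'}$ over the blocks $\chi'\subseteq W\cdot\chi$. By Lemma~\ref{blocks} we have $\cK(V)=\cK'(V)$. The $Q$-equivariant surjection $E\to a\theta$ gives maps
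$$k\hookrightarrow E^*\otimes a\theta,\qquad E\otimes(-a\theta)\twoheadrightarrow k .$$
Let $N$ be the cokernel of the first or the kernel of the second. Its weights are non-zero elements of $\Z\Phi$ of norm at most $2a\|\theta\|$. By Lemmas~\ref{blocks} and~\ref{separation}, no block contained in $W\cdot\chi$ occurs in $\H_\bullet(\fu,V\otimes N)$. So $\cK'(V\otimes N)=0$, and both maps become isomorphisms under $\cK'(V\otimes-)$.
\end{proof}

\section{Cohomological consequences}

\subsection{Concentration of de Rham cohomology}
For $V\in\Rep(Q)$ the inclusion $\cO(-pD)\subseteq\cO(-D)$ induces a quasi-isomorphism
\begin{equation}\label{boundary}
\cK(V)(-D)=\Fr_*\DR(\cC(V)(-pD))[d]\xrightarrow{\ \sim\ }\Fr_*\DR(\cC(V)(-D))[d].
\end{equation}
Indeed, by d\'evissage we may replace $\cC(V)$ by $\cO_X$. In log coordinates both complexes split according to the exponents of monomials modulo $p$, and only the summand with all exponents divisible by $p$ has cohomology. That summand is the same in the two complexes. See also \cite[\S3]{Hara}.

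\begin{theorem}\label{concentration}
There is $c_1$ such that for every $c_1$-deep $V\in\Rep_\chi(G)$,
$$\H^i(X,\cK(V)(-D))=0\ \text{ for }i>0,\qquad\H^i(X,\cK(V))=0\ \text{ for }i<0 .$$
If $\m$ is cuspidal, then $\H^i(X,\cK(V))_\m=0$ for $i\ne0$ and $\H^i_{\dR}(X,V)_\m=0$ for $i\ne d$.
\end{theorem}

\begin{proof}
Let $a=\lceil4c_0(1+\|V\|/p)\rceil$ and $E=V(a\theta)$. For large $c_1$ we have $2a\|\theta\|<\delta(\chi)$. By Corollary~\ref{translation} and \eqref{boundary}, the first group is a direct summand of
$$\H^{d+i}\Big(X,\ \DR\big(\cE((V\otimes E^*)^\sigma)\otimes\omega^{pa}(-D)\big)\Big).$$
The terms of this de Rham complex are $\cE(N)\otimes\omega^{pa}(-D)$, where $N=(V\otimes E^*)^\sigma\otimes\wedge^j\fu^*$ satisfies
$$\|N\|\le\|V\|+a\|\theta\|+c .$$
Thus translation has raised the norm by $O(a)$, while it has raised the power of $\omega$ by $pa$.

Since $\delta(\chi)\le p/2$, we have $p\ge2c_1$, $\|V\|\le p^2/2c_1$ and $a\|\theta\|\le p/4$. So for large $c_1$ we get $\|N\|\le p^2/c_0$, and
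$$c_0(p+\|N\|)\le pa/4+c_0(a\|\theta\|+c)\le pa .$$
By Proposition~\ref{vanishing} the terms have no higher cohomology. Hence the hypercohomology vanishes above degree $d$.

In the same way, the second group is a summand of $\H^{d+i}$ of $\DR(\cE((V\otimes E)^\sigma)\otimes\omega^{-pa})$. By Proposition~\ref{vanishing} the terms of this complex have no cohomology below degree $d$. This proves the first assertion.

Now let $\m$ be cuspidal. By \eqref{cartier} and d\'evissage, $\cK(V)(-D)\to\cK(V)$ is an isomorphism on cohomology localized at $\m$. So that cohomology lies in degree $0$. For the last claim, apply the first assertion to the module $V'$ with $V'^\sigma=V$. It shows that $\DR(\cE(V)(-D))$ has no cohomology above degree $d$, and that $\DR(\cE(V))$ has none below degree $d$. By the stupid filtration these two complexes have the same cohomology at $\m$.
\end{proof}

\subsection{The Matsushima formula}
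We define
$$\bM_\chi(V)=\H^0(X,\cK_\chi(V)).$$
It is a direct summand of $\H^0(X,\cK(V))=\H^d_{\dR}(X,V^\sigma)$. We enlarge $c_1$ so that $c_1\ge2$ and so that Corollary~\ref{summand} applies when $\delta(\chi)\ge c_1$. By (L1) we can choose $C\ge c_1$ such that $\H^i(G/Q,N)$ is $c_1$-deep whenever $N$ is $C$-deep.

\begin{proof}[Proof of Theorem~\ref{thmA}]
By Theorem~\ref{concentration}, the cohomological functor $\H^\bullet(X,\cK_\chi(-))_\m$ is concentrated in degree $0$ on $c_1$-deep modules. So $\bM_\chi(-)_\m$ is exact on them, and (1) follows.

For (2), Corollary~\ref{summand} gives
$$\H^i(X,\cE(N\otimes\eta))=\H^i(X,\cK_\chi(\RInd N)).$$
The truncations of $\RInd N$ give a spectral sequence of $\mathbb{T}$-modules, natural in $N$,
$$E_2^{s,t}=\H^s\big(X,\cK_\chi(\H^t(G/Q,N))\big)_\m\Longrightarrow\H^{s+t}(X,\cE(N\otimes\eta))_\m .$$
Its terms vanish for $s\ne0$, which proves (2).
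\end{proof}

It remains to compute the dimension of $\bM_\chi$. For a $G$-module $V$ put
$$m(V)=\sum_i(-1)^{d+i}\dim\H^i_{\et}(\Sh_{\overline{\Q}_p},V|_{G(\F_p)})_\m .$$

\begin{prop}\label{multiplicity}
Let $\m$ be cuspidal and let $V\in\Rep_\chi(G)$ be $c_1$-deep.
\begin{enumerate}
\item We have $\dim\H^d_{\dR}(X,V)_\m=m(V)$.
\item If $\m$ is stable, then $\dim\bM_\chi(V)_\m=m(V)/|W^M|$.
\item If $\Sh$ is compact, then $\dim\bM_\chi(V)=v\cdot\dim V$.
\end{enumerate}
\end{prop}

\begin{proof}
All these quantities are additive in $V$, by Theorem~\ref{concentration}. By (L1) we may assume $V=V(\lambda)$, and $\lambda$ is regular because $\delta(\lambda)\ge2$. This module lifts to $W(k)$, so its de Rham and \'etale Euler characteristics at $\m$ can be computed in characteristic $0$. There they agree by (G5). This proves (1).

Computing the de Rham Euler characteristic term by term, and using \eqref{weyl}, we find
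\begin{equation}\label{euler}
m(V(\lambda))=\sum_{w\in W^M}(-1)^{\ell(w)}e_\m(w\cdot\lambda).
\end{equation}
Now take $w\in W^M$ with $w\cdot\lambda\in\chi$. The class of $\RInd V_M(w\cdot\lambda)$ is $(-1)^{\ell(w)}[V(\lambda)]$. Taking Euler characteristics in Corollary~\ref{summand} gives
$$\dim\bM_\chi(V(\lambda))_\m=(-1)^{\ell(w)}e_\m(w\cdot\lambda).$$
With \eqref{euler} this proves (2). If $\Sh$ is compact, we sum the last equation over all $\m$. By Hirzebruch's proportionality principle \cite{Hir}, the Euler characteristic of $\omega(w\cdot\lambda+\eta)$ is $v\cdot(-1)^{\ell(w)}\dim V(\lambda)$. This proves (3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corB}]
The first assertion follows from Theorem~\ref{thmA}(2) and Proposition~\ref{multiplicity}(3). For large $C$ the same identity holds in characteristic $0$, where both sides are concentrated in one and the same degree \cite{GS}. On either side, let $r_i$ be the rank of $\H^i$ over $W(k)$ and $t_i$ the dimension of the kernel of $p$ on it. The dimension of $\H^i$ over $k$ is $r_i+t_i+t_{i+1}$, and $t_0=0$. The second assertion follows by induction on $i$.
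\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Since $\m$ is concentrated,
$$m(V)=\sum_F[V|_{G(\F_p)}:F]\cdot\dim\H^d_{\et}(\Sh_{\overline{\Q}_p},F)_\m .$$
Part (1) follows from Theorem~\ref{concentration} and Proposition~\ref{multiplicity}(1). Part (2) follows from Theorem~\ref{thmA}(2) and Proposition~\ref{multiplicity}(2).
\end{proof}

\subsection{Non-generic weights}
In this subsection $G^{\mathrm{der}}$ is simply connected. To prove Theorem~\ref{thmD} we show that a coherent class of small depth forces a Serre weight of small depth.

\begin{lemma}\label{restriction}
If $\lambda$ is dominant and $F(\lambda')$ is a Jordan--H\"older factor of $L(\lambda)|_{G(\F_p)}$, then $|\delta(\lambda')-\delta(\lambda)|\le c\|\lambda\|/p$.
\end{lemma}

\begin{proof}
Let $h(\lambda)=\sum_{\alpha>0}\langle\lambda,\alpha^\vee\rangle$. We prove the bound $h(\lambda)/(p-1)$ by induction on $h(\lambda)$. There is nothing to prove if $\lambda\in X_1(T)$. Otherwise write $\lambda=\lambda_0+p\lambda_1$, with $\lambda_0\in X_1(T)$, $\lambda_1$ dominant and $h(\lambda_1)>0$.

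By Steinberg's tensor product theorem, $L(\lambda)$ has the same restriction to $G(\F_p)$ as $L(\lambda_0)\otimes L(\lambda_1')$, where $\lambda_1'$ is the image of $\lambda_1$ under a diagram automorphism. A composition factor $L(\lambda'')$ of this product satisfies $h(\lambda'')\le h(\lambda)-(p-1)h(\lambda_1)$. By (L2) it also satisfies $|\delta(\lambda'')-\delta(\lambda)|\le\|\lambda_1\|\le h(\lambda_1)$. We conclude by induction.
\end{proof}

The next result is a quantitative form of the lifting of torsion eigensystems due to Boxer \cite{Box} and Goldring--Koskivirta \cite{GK}. A Koszul complex takes the place of their Hasse invariants.

\begin{prop}\label{elimination}
There is $c_2$ such that the following holds for $p\ge c_2$ and $r\le p^2/c_2$. Let $N\in\Rep_\chi(M)$ with $\|N\|\le r$, and suppose that $\H^\bullet(X,\cE(N\otimes\eta)(-D))_\m\ne0$. Then there is $F(\lambda')\in W(\m)$ with
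$$\delta(\lambda')\le\delta(\chi)+c_2(1+r/p).$$
\end{prop}

\begin{proof}
The $Q$-module $A=V(\theta)^*\otimes\theta$ has a non-zero fixed vector. Exterior multiplication by it makes $[A\to\wedge^2A\to\cdots]$ a resolution of $k$. Let $a=\lceil4c_0(1+r/p)\rceil$. The $a$th tensor power of this complex is a finite resolution of $k$ by sums of modules $E\otimes j\theta$, where
$$E\in\Rep(G),\qquad a\le j\le a\dim A,\qquad\|E\|\le j\|\theta\| .$$
Applying $\cC$, we get a Hecke equivariant resolution of $\cO_X$ by sums of bundles $\cE(E^\sigma)\otimes\omega^{pj}$. So there are $E$ and $j$ as above, and a composition factor $L_M(\nu)$ of $N\otimes E^\sigma$, with
$$\H^\bullet\big(X,\cE(L_M(\nu+\eta))\otimes\omega^{pj}(-D)\big)_\m\ne0 .$$
We have $\|\nu\|\le r+j\|\theta\|$, and $\delta(\nu)\le\delta(\chi)+j\|\theta\|$ by (L2).

Put $\lambda=\nu+pj\theta$. For large $c_2$ the estimates in the proof of Theorem~\ref{concentration} show that Proposition~\ref{vanishing} applies to $L_M(\nu+\eta)$ and $V_M(\nu+\eta)$, with $n=pj$. So the class above lies in degree $0$, and hence $\H^0(X,\omega(\lambda+\eta)(-D))_\m\ne0$. This last sheaf has no higher cohomology, so $\m$ occurs in its $\H^0$ in characteristic $0$.

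The weight $\lambda$ is dominant, since $pj\ge\|\nu\|$. By (G5), the group $\H^d_{\et}(\Sh_{\overline{\Q}_p},V(\lambda))_\m$ has positive rank over $W(k)$. It is therefore non-zero over $k$, and some Jordan--H\"older factor $F(\lambda')$ of $V(\lambda)|_{G(\F_p)}$ lies in $W(\m)$. We have $\delta(\lambda)=\delta(\nu)$, and both $j$ and $\|\lambda\|/p$ are at most $c(1+r/p)$. The linkage principle and Lemma~\ref{restriction} give the bound on $\delta(\lambda')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
The hypothesis gives $p\ge2C'$ and $r\le p^2/2C'$. We take $C'$ large with respect to $C$ and $c_2$. By Theorem~\ref{thmC} only the weights which are not $C$-deep remain, and we show that both sides vanish for them.

Let $\kappa$ be $M$-dominant with $\|\kappa\|\le r$ and $\delta(\kappa)<C(1+r/p)$. Then $\H^\bullet(X,\omega(\kappa+\eta))_\m=0$, by Proposition~\ref{elimination} and cuspidality. By (L1) and Lemma~\ref{restriction}, the Jordan--H\"older factors of $\H^i(G/B,\kappa)|_{G(\F_p)}$ have depth at most $(C+c)(1+r/p)$. So they are not in $W(\m)$.

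Let $\lambda\in X_1(T)$ not be $C$-deep. Since $\|\lambda\|\le cp$, we have $\delta(\lambda)\le cC$, and so $F(\lambda)\notin W(\m)$. By (G2), the graded complex of $\DR(\cE(L(\lambda)))$ for the Hodge filtration has cohomology sheaves $\cE(\H_j(\fu,L(\lambda))\otimes\eta)$. The $M$-modules $\H_j(\fu,L(\lambda))$ have norm at most $cp$, and by Lemma~\ref{blocks} their blocks have depth $\delta(\lambda)$. By Proposition~\ref{elimination} these sheaves have no cohomology at $\m$. Hence $\H^\bullet_{\dR}(X,L(\lambda))_\m=0$.
\end{proof}

\subsection{Examples}

\begin{example}[Vanishing theorems]
Let $\m$ be cuspidal, and let $\kappa$ be $M$-dominant and $C$-deep. By Theorem~\ref{thmA}, every vanishing theorem on $G/B$ gives one on $X$. If $\kappa$ is dominant, then $\H^i(X,\omega(\kappa+\eta))_\m=0$ for $i>0$, by Kempf's theorem. If $\kappa$ is not dominant, then $\H^0(X,\omega(\kappa+\eta))_\m=0$. Statements of these two kinds are assumed in \cite{Or2}.

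Next let $\kappa=s_\beta\cdot\lambda$, with $\lambda\in X_1(T)$ and $\beta$ a simple root outside $M$. Then $\H^\bullet(G/B,\kappa)$ lies in degree $1$ \cite[II.5.4]{Jan}, and hence so does $\H^\bullet(X,\omega(\kappa+\eta))_\m$. For the Siegel threefold this recovers the two vanishing results for $\H^2$ which are proved in \cite[\S4.2]{Or1} using Ekedahl--Oort strata.
\end{example}

\begin{example}[The depth condition]\label{sharp}
Some distance from the walls is needed. For compact $\Sh$ and $\kappa=0$ we have $\H^d(X,\Omega^d)\ne0$, but $\H^d(G/B,0)=0$.

The term $\|\kappa\|/p$ is needed too. Consider a Hilbert modular surface with $p$ inert, so that $\eta=(2,2)$. Let $h$ be the partial Hasse invariant of weight $(-1,p)$. Let $f$ be an eigenform of weight $(b,b)$ with cuspidal eigensystem, where $3\le b<p/2-1$. Then $fh^{2b}$ is a non-zero section of $\omega(\kappa+\eta)$ for $\kappa=(-b-2,\,2bp+b-2)$, whereas $\H^0(G/B,\kappa)=0$. Here
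$$\delta(\kappa)=b-1\ge\tfrac14(1+\|\kappa\|/p).$$
So Theorem~\ref{thmA}(2) fails for $\tfrac14$-deep weights, however large their depth.
\end{example}

\end{document}
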